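\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\red}{\mathrm{red}}
\newcommand{\tr}{\operatorname{tr}}

\title{Kron Reduction of Graphs with Optimal Fill-In}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a weighted graph with $m$ boundary nodes. Kron reduction eliminates all other nodes and preserves the effective resistances among the boundary nodes, but it typically creates all $\binom m2$ edges. We determine how much of this fill-in is needed when a relative error $\eps$ is tolerated. Every network has a reduction on its boundary nodes with $O(m/\eps)$ edges that preserves all effective resistances within a factor $1\pm\eps$, the spectrum within a factor $1\pm\sqrt\eps$, and all degrees and self-loops exactly. A matching lower bound shows that the worst-case number of edges is of order $m^2/(1+m\eps)$ for all $m$ and all $0\le\eps\le1/2$. This removes all logarithmic factors from the known bounds on resistance sparsifiers and proves a conjecture of Kalman and Krauthgamer. We also show that the Kron-reduced matrix is approximated spectrally, within $1\pm\eps$, by that of a reweighted minor of the original graph with $O(m/\eps^2)$ edges. This removes the logarithm from a theorem of Li and Schild.
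\end{abstract}

\section{Introduction}

Consider a connected weighted graph on $n$ nodes with Laplacian matrix $Q$, possibly with self-loops, and a set $\alpha$ of $m$ boundary nodes. The Schur complement $Q_\red$ of $Q$ onto $\alpha$ is the Laplacian of a smaller graph, called the Kron reduction. D\"orfler and Bullo \cite{DB} proved that it has the same effective resistances as the original graph and an interlacing spectrum. They also identified the cost: each connected set of eliminated nodes turns its boundary neighbors into a clique.

This paper asks how much of that cost can be avoided. How many edges does a reduced network need if its resistances may be off by one part in $1/\eps$? Can its loads, degrees, and spectrum be retained at the same time? Does it help to keep some interior nodes? Can the reduction respect the topology of the original graph, for example its planarity?

\subsection*{Electrical Networks and Fill-In}
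Interpret the edge weights as branch conductances and the self-loops as conductances to the ground. The voltages $V$ and injected currents $I$ then satisfy $I=QV$. If current is injected only at the boundary, elimination of the interior voltages leaves $I[\alpha]=Q_\red V[\alpha]$, so the two circuits cannot be distinguished at their terminals \cite{Kron}.

The smaller circuit may have many more branches. A star with $m$ terminals has $m$ branches, and its Kron reduction has $\binom m2$. Since the effective resistances determine the reduced network, no exact reduction onto the terminals is sparser. Any saving has to be paid for in accuracy, and we determine the rate of exchange.

\subsection*{Literature Review}
The exact theory is developed in \cite{DB}, where the synthesis of sparse reductions is listed as an open direction. In circuit simulation, fill-in is reduced by retaining selected interior nodes \cite{RS}.

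For approximate reductions, the theorem of Batson, Spielman, and Srivastava \cite{BSS}, applied to $Q_\red$, gives $O(m/\eps^2)$ edges. This is optimal if the whole quadratic form is to be preserved. Dinitz, Krauthgamer, and Wagner \cite{DKW} conjectured that $m\,\mathrm{polylog}(m)/\eps$ edges suffice for the effective resistances alone, and Chu et al.\ \cite{Chu} proved this. A nearly linear time construction is given in \cite{JSSTZ}. The smallest bound of this form known to us is $O(m\log^{3.5}m/\eps)$, due to Lau, Wang, and Zhou \cite{LWZ} and stated for unweighted graphs. These constructions rely on decompositions into short cycles or expanders. In the other direction, Kalman and Krauthgamer \cite{KK} proved the lower bound $\Omega(m/\sqrt\eps)$ and conjectured $\Omega(m/\eps)$, both for $\eps>1/m$.

For reductions that are minors of the original graph, Li and Schild \cite{LS} obtained a spectral approximation with $O(m\log m/\eps^2)$ edges. Logarithms have recently been removed from the different problem of Eulerian spectral sparsification \cite{PSZZ}.

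\subsection*{Contributions}
The paper makes three contributions.

First, Theorem \ref{thm:main} extends the resistive invariance and the interlacing of \cite[Theorems 3.9 and 3.5]{DB} from the exact reduction to every edge budget. It gives relative resistance error $\eps$ with $O(m/\eps)$ edges, for arbitrary weights and self-loops, and it controls all four-terminal transfer resistances as well.

Second, Theorem \ref{thm:lower} shows that this bound is optimal for the whole range of $m$ and $\eps$, which proves the conjecture of \cite{KK}. For $\eps\ge m^{-0.9}$ the bound remains optimal even if the reduced network may contain arbitrary interior nodes.

Third, Theorem \ref{thm:minor} improves the bound of \cite{LS} for minors to $O(m/\eps^2)$.

Several of our tools are borrowed. Sparsification by partial coloring is due to Reis and Rothvoss \cite{RR}, and linear side constraints were added in \cite{JRT}. Our deterministic walk follows \cite{PV,LWZ}, with a barrier in the spirit of \cite{BSS}, and it treats tight constraints as in \cite{LM}. The idea of combining a spectral error $\sqrt\eps$ with a first-order error $\eps$ comes from \cite{Chu}, and the delete-or-contract step comes from \cite{LS}. The main new ingredient is Lemma \ref{lem:frame}. It turns the simultaneous control of all resistances into a balancing problem for short vectors, so that no graph decomposition and no union bound are needed.

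\subsection*{Paper Organization}
Section \ref{sec:setup} states the reduction problem and two applications. Section \ref{sec:analysis} contains the results and their proofs. Section \ref{sec:conc} discusses what remains open.

\subsection*{Preliminaries and Notation}

{\em Vectors and matrices:} We write $\one$ for the all-ones vector, $e_i$ for the $i$th unit vector, and $M^\dagger$ for the Moore--Penrose inverse. The symbol $\|\cdot\|$ denotes the Euclidean or spectral norm, and $\|\cdot\|_F$ the Frobenius norm. For symmetric matrices, $\preceq$ is the semidefinite order and $\lambda_1\le\lambda_2\le\cdots$ are the eigenvalues. Logarithms are natural.

{\em Algebraic graph theory:} All networks are undirected and connected. An {\em edge} $f=\{i,j\}$ joins two distinct nodes and has a weight $c_f>0$. Self-loops are not counted as edges. With $b_f=b_{ij}=e_i-e_j$, the Laplacian is $L=\sum_f c_fb_fb_f^T$. The {\em loopy Laplacian} $Q$ is the sum of $L$ and the nonnegative diagonal matrix of self-loop weights. It is {\em loop-less} if $Q=L$, and {\em strictly loopy} otherwise. In the latter case $Q$ is positive definite.

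{\em Effective resistance:} In the strictly loopy case we give the ground the index $0$, and put $e_0=0$ and $\alpha_0=\alpha\cup\{0\}$. In the loop-less case we put $\alpha_0=\alpha$. The {\em transfer resistances} and {\em effective resistances} are
\[
Z_{ij,k\ell}=b_{ij}^TQ^\dagger b_{k\ell},\qquad R_{ij}=Z_{ij,ij}.
\]
Thus $Z_{ij,k\ell}$ is the voltage between $i$ and $j$ when a unit current enters at $k$ and leaves at $\ell$. We use the Dirichlet, Thomson, and Rayleigh principles in their usual form \cite{DS}.

\section{Problem Setup and Applications}\label{sec:setup}

\subsection{The Sparse Kron Reduction Problem}

Let $\alpha=\{1,\dots,m\}$ with $2\le m\le n$, and let $\beta$ be the set of remaining nodes. The Kron-reduced matrix is
\[
Q_\red=Q[\alpha,\alpha]-Q[\alpha,\beta]\,Q[\beta,\beta]^{-1}Q[\beta,\alpha].
\]
We allow $m=n$, in which case $Q_\red=Q$. The following facts are from \cite[Lemma 2.1 and Theorems 3.5, 3.7, 3.9]{DB}.

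\begin{lemma}[\bf Exact Kron Reduction]\label{lem:exact}
The following statements hold:
\begin{enumerate}
\item[1)] {\bf Closure:} $Q_\red$ is the loopy Laplacian of a connected graph $G_\red$. It is loop-less if and only if $Q$ is.
\item[2)] {\bf Interlacing:} $\lambda_r(Q)\le\lambda_r(Q_\red)\le\lambda_{r+n-m}(Q)$ for $1\le r\le m$.
\item[3)] {\bf Invariance:} For $i,j,k,\ell\in\alpha_0$, the value $Z_{ij,k\ell}$ is the same for $Q$ and for $Q_\red$.
\end{enumerate}
\end{lemma}

Statement 3) is given in \cite{DB} for effective resistances. The general case holds because $QV=b_{k\ell}$ implies $Q_\red V[\alpha]=b_{k\ell}$. We write $L_\red$ for the loop-less Laplacian of $G_\red$.

\begin{definition}[\bf Approximate Reduction]
An {\em $\eps$-reduction} of $(Q,\alpha)$ is a network on the nodes $\alpha$, loop-less if and only if $Q$ is, whose effective resistances satisfy $|\tilde R_{ij}-R_{ij}|\le\eps R_{ij}$ for all $i,j\in\alpha_0$. We let $N_\eps(m)$ be the least integer such that every network with $m$ boundary nodes has an $\eps$-reduction with at most that many edges.
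\end{definition}

The problem is to determine $N_\eps(m)$. Lemma \ref{lem:exact} gives $N_\eps(m)\le\binom m2$.

\subsection{Reduction of Integrated Circuits}

Large resistor networks extracted from chip layouts are reduced in order to evaluate the resistances between their terminals \cite{RS}. The cost of later simulations depends on the number of branches. Our results show that $O(1/\eps)$ branches per terminal always suffice, however large the interior is. If a planar layout must stay planar, then $O(1/\eps^2)$ branches per terminal suffice.

\subsection{Sensitivity Factors in Power Flow}

In the DC power flow model, $Z_{ij,k\ell}$ is the change in the angle difference between buses $i$ and $j$ per unit of power sent from $k$ to $\ell$. Approximating the effective resistances does not by itself control these factors well. Indeed, $2Z_{ij,k\ell}=R_{i\ell}+R_{jk}-R_{ik}-R_{j\ell}$, and the four terms are large when the two pairs are far apart. Our error bound $\eps\sqrt{R_{ij}R_{k\ell}}$ does not depend on the distance between the pairs.

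\section{Sparse Kron Reduction of Graphs}\label{sec:analysis}

We first prove three lemmas about vectors and matrices, and then apply them to networks. The constants have not been optimized.

\subsection{Preliminary Results on Difference Vectors and Partial Reweighting}

A set of $q$ points determines about $q^2$ directions. The first lemma places all of them in the symmetric convex hull of a family whose total squared length is only $O(q)$.

\begin{lemma}[\bf Frame for Difference Vectors]\label{lem:frame}
Let $y_1,\dots,y_q$ be points of a Euclidean space. There is a finite family $\Psi$ of vectors with $\sum_{\psi\in\Psi}\|\psi\|^2\le25600\,q$ such that every difference has a representation
\[
y_i-y_j=\sum_{\psi\in\Psi}a_\psi\psi\qquad\text{with}\qquad\sum_{\psi\in\Psi}|a_\psi|\le\|y_i-y_j\|.
\]
\end{lemma}

The set $S$ in the proof is a density net in the sense of \cite{CDG}, and the recursion resembles the hierarchy of \cite{TZ}. Each level stretches distances by a constant factor. We compensate by lengthening the vectors of that level, which is affordable because there are few of them.

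\begin{proof}
We use induction on $q$ and may assume that the points are distinct. Put $d_{ij}=\|y_i-y_j\|$ and $u_{ij}=(y_i-y_j)/d_{ij}$. If $q\le200$, take all the $u_{ij}$.

Let $q>200$. Let $\mathcal N_i$ index $200$ points nearest to $y_i$, including $y_i$ itself, and put $r_i=\max_{j\in\mathcal N_i}d_{ij}$. Then $d_{ij}\ge r_i$ for $j\notin\mathcal N_i$. Scan the indices in order of nondecreasing $r_i$, and add $i$ to a set $S$ if $\mathcal N_i$ is disjoint from $\mathcal N_s$ for all $s$ already in $S$. Then $|S|\le q/200$. For $i\notin S$ there is $\pi(i)\in S$ with $r_{\pi(i)}\le r_i$ and $\mathcal N_{\pi(i)}\cap\mathcal N_i\ne\emptyset$, so that $d_{i\pi(i)}\le2r_i$. For $i\in S$ put $\pi(i)=i$.

Let $\Psi_0$ consist of the vectors $u_{ij}$ with $j\in\mathcal N_i\setminus\{i\}$ and the vectors $u_{i\pi(i)}$ with $i\notin S$. These are at most $200q$ unit vectors. Let $\Psi_S$ be the family given by the induction hypothesis for the points indexed by $S$. Define $\Psi=8\Psi_0\cup10\Psi_S$. Its total squared length is at most
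\[
64\cdot200\,q+100\cdot25600\,q/200=25600\,q.
\]

Let $i\ne j$. If $j\in\mathcal N_i$ or $i\in\mathcal N_j$, a single coefficient of size $d_{ij}/8$ represents $y_i-y_j$. Otherwise $r_i,r_j\le d_{ij}$, and the three terms in
\[
y_i-y_j=(y_i-y_{\pi(i)})+(y_{\pi(i)}-y_{\pi(j)})+(y_{\pi(j)}-y_j)
\]
have lengths at most $2d_{ij}$, $5d_{ij}$, and $2d_{ij}$. Represent the outer terms by $8\Psi_0$ and the middle term by $10\Psi_S$. The absolute values of the coefficients sum to at most $(\frac28+\frac5{10}+\frac28)d_{ij}=d_{ij}$.
\end{proof}

Spectral errors will be controlled by a barrier function. Given integers $p,N\ge1$, put $\theta=32\sqrt{p/N}$. For symmetric $X\in\R^{p\times p}$ define
\begin{equation}\label{eq:Phi}
\Phi(X)=\frac Np\,\min_{u>\|X\|}\Bigl\{2p\Bigl(\frac u\theta-1\Bigr)-\log\det\frac{u^2I-X^2}{\theta^2}\Bigr\}.
\end{equation}
The minimum is attained, since the expression tends to infinity at both ends of the interval.

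\begin{lemma}[\bf Properties of the Barrier]\label{lem:barrier}
The following statements hold:
\begin{enumerate}
\item[1)] {\bf Confinement:} $\Phi\ge0$ and $\Phi(0)=0$. If $\Phi(X)\le N$, then $\|X\|<3\theta$.
\item[2)] {\bf Second-order bound:} For each $X$ there are positive definite matrices $B_+$ and $B_-$, whose sum $B$ has trace $2p/\theta$, with the following property. For symmetric $E$ put
\[
h(E)=\|B_+^{1/2}EB_+^{1/2}\|_F^2+\|B_-^{1/2}EB_-^{1/2}\|_F^2 .
\]
Then $h(vv^T)\le(v^TBv)^2$ for every vector $v$, and $h(E)\le1/4$ implies
\begin{equation}\label{eq:second}
\Phi(X+E)\le\Phi(X)+\frac Np\Bigl(\tr\bigl((B_--B_+)E\bigr)+h(E)\Bigr).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ attain the minimum and put $y=u/\theta$. Since $\det(u^2I-X^2)\le u^{2p}$, we have $\Phi(X)\ge2N(y-1-\log y)\ge0$. Taking $u=\theta$ shows $\Phi(0)=0$. For $y\ge3$ the lower bound exceeds $N$. This proves statement 1).

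Put $B_\pm=(uI\pm X)^{-1}$. The derivative in $u$ vanishes at the minimum, which gives $\tr B=2p/\theta$. Also $h(vv^T)=(v^TB_+v)^2+(v^TB_-v)^2\le(v^TBv)^2$.

If $h(E)\le1/4$, the matrices $E_\pm=B_\pm^{1/2}EB_\pm^{1/2}$ have norm at most $1/2$. Hence $uI\pm(X+E)$ is positive definite, and $u$ is admissible for $X+E$. At this $u$, replacing $X$ by $X+E$ changes the expression in braces in \eqref{eq:Phi} by
\[
-\log\det(I+E_+)-\log\det(I-E_-).
\]
The inequality $\log(1+t)\ge t-t^2$ for $|t|\le1/2$, applied to the eigenvalues, gives \eqref{eq:second}.
\end{proof}

The next lemma removes a quarter of the terms from a sum of rank-one matrices. Its spectral conclusion is the matrix partial coloring theorem of \cite{RR,JRT,LWZ}. We need it together with an entrywise conclusion, of the kind familiar from partial colorings for the Koml\'os problem \cite{Spencer}.

\begin{lemma}[\bf Partial Reweighting]\label{lem:partial}
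Let $N\ge16m$, and let $v_1,\dots,v_N\in\R^m$ satisfy $\sum_fv_fv_f^T\preceq I$. Let $\Psi\subset\R^m$ be a finite family with $\sum_\psi\|\psi\|^2\le w$, where $w>0$. Let $\mathcal H\subseteq\R^N$ be a subspace of codimension at most $m$. Write $X(x)=\sum_fx_fv_fv_f^T$. There is $x\in\mathcal H\cap[-1,1]^N$ with the following properties:
\begin{enumerate}
\item[1)] {\bf Sparsity:} At least $N/4$ coordinates of $x$ equal $-1$.
\item[2)] {\bf Spectral error:} $\|X(x)\|\le96\sqrt{m/N}$.
\item[3)] {\bf Entrywise error:} $|\psi^TX(x)\psi'|\le64\,w/N$ for all $\psi,\psi'\in\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a polytope on which property 3) holds and few of its constraints can be tight. Let $T(x)$ be the matrix with entries $\psi^TX(x)\psi'$. Then
\[
\omega_f:=\|T(e_f)\|_F=\sum_\psi(\psi^Tv_f)^2,\qquad\sum_f\omega_f\le w.
\]
At most $N/16$ indices have $\omega_f>16w/N$. Restrict the linear map $T$ to the other coordinates. Its squared singular values then sum to at most $16w^2/N$, so at most $N/16$ singular values exceed $16w/N$. Hence there is a subspace $\mathcal H'\subseteq\mathcal H$, of codimension at most $3N/16$ in $\R^N$, on which $\|T(x)\|_F\le16w\|x\|/N$.

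Put $\tau=64w/N$ and
\[
\mathcal P=\{x\in\mathcal H':\ |x_f|\le1\text{ for all }f,\quad|\psi^TX(x)\psi'|\le\tau\text{ for all }\psi,\psi'\}.
\]
On $\mathcal P$ we have $\|T(x)\|_F^2\le256w^2/N=\tau^2N/16$. So at each point of $\mathcal P$ at most $N/16$ constraints of the second kind are tight.

We now walk in $\mathcal P$, starting at $0$, without decreasing
\[
J(x)=\|x\|^2-\Phi(X(x)).
\]
Here $\Phi$ is taken with $p=m$. Suppose that the current point $x$ has fewer than $N/2$ coordinates equal to $\pm1$. Apply Lemma \ref{lem:barrier} at $X(x)$, and put $\beta_f=v_f^TBv_f$. Then $\sum_f\beta_f\le2m/\theta$. Call $f$ heavy if $\beta_f>32m/(\theta N)$. At most $N/16$ indices are heavy.

Let $\mathcal Z$ be the space of all $z\in\mathcal H'$ that vanish at the heavy indices and are annihilated by every constraint that is tight at $x$. Then
\[
\dim\mathcal Z\ge N-\frac{3N}{16}-\frac N{16}-\frac N{16}-\frac N2\ge\frac N8.
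\]
The quadratic form $z\mapsto h(X(z))$ is positive semidefinite. On the non-heavy coordinates its trace is at most the sum of their $\beta_f^2$, which is at most $64m^2/(\theta^2N)$. Therefore some unit vector $z\in\mathcal Z$ satisfies
\[
h(X(z))\le\frac{512\,m^2}{\theta^2N^2}=\frac m{2N}\le\frac14 .
\]
By \eqref{eq:second}, there is a real number $g$ such that
\[
J(x+sz)\ge J(x)+gs+s^2/2\qquad\text{for }|s|\le1.
\]
Choose the sign of $z$ so that $g\ge0$, and move to $x+sz$ for the largest $s\in(0,1]$ with $x+sz\in\mathcal P$.

Tight constraints stay tight. If $s=1$, then $J$ grows by at least $1/2$. If $s<1$, then a constraint that does not annihilate $z$ becomes tight, so the rank of the tight constraints grows. Since $0=J(0)\le J\le N$, the walk ends after at most $3N$ steps.

At the final point at least $N/2$ coordinates equal $\pm1$. Moreover $\Phi(X(x))\le\|x\|^2\le N$, so property 2) follows from Lemma \ref{lem:barrier}. Replacing $x$ by $-x$ if necessary gives property 1).
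\end{proof}

\subsection{Topological, Algebraic, Resistive, and Spectral Properties}

We can now state the main result.

\begin{theorem}[\bf Sparse Kron Reduction]\label{thm:main}
Let $C=2\cdot10^7$. For every network $Q$, every set $\alpha$ of $m\ge2$ boundary nodes, and every $\eps\in(0,1)$, there is a network on $\alpha$, with loopy Laplacian $\tilde Q$ and loop-less Laplacian $\tilde L$, for which the following statements hold:
\begin{enumerate}
\item[1)] {\bf Topology:} It is a connected reweighted subgraph of $G_\red$ with at most $Cm/\eps$ edges.
\item[2)] {\bf Degrees and self-loops:} $\tilde Q$ has the same diagonal and the same row sums as $Q_\red$.
\item[3)] {\bf Resistances:} For all $i,j,k,\ell\in\alpha_0$,
\[
|\tilde Z_{ij,k\ell}-Z_{ij,k\ell}|\le\eps\sqrt{R_{ij}R_{k\ell}}.
\]
In particular, $\tilde Q$ is an $\eps$-reduction of $(Q,\alpha)$.
\item[4)] {\bf Spectrum:} $(1-\sqrt\eps)L_\red\preceq\tilde L\preceq(1+\sqrt\eps)L_\red$, and for $1\le r\le m$,
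\[
(1-\sqrt\eps)\lambda_r(Q)\le\lambda_r(\tilde Q)\le(1+\sqrt\eps)\lambda_{r+n-m}(Q).
\]
\end{enumerate}
\end{theorem}

For $\eps\le2C/m$ one may take $\tilde Q=Q_\red$, which is the exact theory of Lemma \ref{lem:exact}. For larger $\eps$ the number of edges falls in proportion to $1/\eps$. With $m=n$, the theorem says that every weighted graph has a resistance sparsifier with $O(n/\eps)$ edges. Statement 4) alone would give a resistance error of order $\sqrt\eps$, so statement 3) improves on it quadratically.

The proof iterates the following step.

\begin{lemma}[\bf One Round of Sparsification]\label{lem:round}
Let $Q$ be a network on $\alpha$ with $N\ge40000\,m$ edges, and put $\delta=96\sqrt{m/N}$. There is a connected reweighted subgraph $Q'$ with at most $3N/4$ edges, and with the same diagonal and row sums, such that $(1-\delta)L\preceq L'\preceq(1+\delta)L$ and
\[
|Z'_{ij,k\ell}-Z_{ij,k\ell}|\le2.5\cdot10^6\,\frac mN\sqrt{R_{ij}R_{k\ell}}\qquad\text{for all }i,j,k,\ell\in\alpha_0 .
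\]
\end{lemma}

\begin{proof}
Note that $\delta\le1/2$. For edges $f$ and indices $i\in\alpha_0$ put
\[
v_f=\sqrt{c_f}\,(L^\dagger)^{1/2}b_f,\qquad y_i=L^{1/2}Q^\dagger e_i .
\]
Then $\sum_fv_fv_f^T\preceq I$. Since $L\preceq Q$, we also have $\|y_i-y_j\|^2\le R_{ij}$.

There are at most $3m/2$ points $y_i$, so Lemma \ref{lem:frame} gives a family $\Psi$ of total squared length at most $w=38400\,m$. Let $\mathcal H$ be defined by the $m$ equations $\sum_{f\ni i}c_fx_f=0$, $i\in\alpha$. Take $x$ from Lemma \ref{lem:partial}, and write $X=X(x)$.

Give edge $f$ the weight $(1+x_f)c_f\ge0$, and leave the self-loops unchanged. At least $N/4$ edges disappear, and
\[
Q'-Q=L'-L=\Delta:=L^{1/2}XL^{1/2}.
\]
The matrix $\Delta$ has zero diagonal and zero row sums, and $-\delta L\preceq\Delta\preceq\delta L$. In particular the new graph is connected.

Put $Y=(Q^\dagger)^{1/2}\Delta(Q^\dagger)^{1/2}$, so that $\|Y\|\le\delta$. The matrices $Q$ and $Q'$ have the same range. Hence
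\[
(Q')^\dagger=(Q^\dagger)^{1/2}(I+Y)^{-1}(Q^\dagger)^{1/2},\qquad(I+Y)^{-1}=I-Y+Y^2(I+Y)^{-1}.
\]
The last term has norm at most $2\delta^2$. It follows that
\[
|Z'_{ij,k\ell}-Z_{ij,k\ell}|\le|(y_i-y_j)^TX(y_k-y_\ell)|+2\delta^2\sqrt{R_{ij}R_{k\ell}}.
\]
Expand both differences by Lemma \ref{lem:frame} and use property 3) of Lemma \ref{lem:partial}. The first term is then at most $(64w/N)\sqrt{R_{ij}R_{k\ell}}$. Finally, $64\cdot38400+2\cdot96^2\le2.5\cdot10^6$.
\end{proof}

{\em Proof of Theorem \ref{thm:main}}.
Start from $Q_0=Q_\red$, and apply Lemma \ref{lem:round} to $Q_t$ as long as its number of edges $N_t$ exceeds $Cm/\eps$. Statements 1) and 2) hold when the process stops.

Since $N_{t+1}\le3N_t/4$, summation over the rounds performed gives
\[
\sum_t\frac m{N_t}\le\frac{4\eps}C,\qquad\sum_t\delta_t\le\frac{96\sqrt{\eps/C}}{1-\sqrt3/2}\le\frac{\sqrt\eps}2 .
\]
Thus every partial product of the factors $1-\delta_t$ is at least $1-\sqrt\eps/2$, and every partial product of the factors $1+\delta_t$ is at most $e^{\sqrt\eps/2}\le1+\sqrt\eps$. This proves the bounds on $\tilde L$. The self-loops are unchanged and nonnegative, so the same bounds relate $\tilde Q$ to $Q_\red$. Interlacing in Lemma \ref{lem:exact} completes statement 4).

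The same estimates give $Q_t\succeq Q_\red/2$ for all $t$. Hence the effective resistances of $Q_t$ are at most twice those of $Q_\red$. The total change in $Z_{ij,k\ell}$ is therefore at most
\[
2\cdot2.5\cdot10^6\cdot\frac{4\eps}C\sqrt{R_{ij}R_{k\ell}}=\eps\sqrt{R_{ij}R_{k\ell}}.
\]
Invariance in Lemma \ref{lem:exact} gives statement 3).
\qquad\endproof

The proof is constructive and deterministic. In exact arithmetic it takes $O(m^2)$ steps of the walk in total. Each step requires a scalar convex minimization and standard linear algebra on matrices of polynomial size.

\subsection{Fill-In and Effective Resistance}

By \cite[Theorem 3.12]{DB}, the boundary resistances of a loop-less network are uniform exactly when the reduced graph is complete and uniformly weighted. The next theorem shows how many edges are forced when the resistances are only nearly uniform. It then derives the optimality of Theorem \ref{thm:main}.

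\begin{theorem}[\bf Optimality of the Fill-In]\label{thm:lower}
The following statements hold:
\begin{enumerate}
\item[1)] {\bf Near-uniformity:} In a loop-less network with $m\ge2$ nodes and $N$ edges, let $\rho$ be the ratio of the largest to the smallest effective resistance between distinct nodes. Then
\[
\rho^2\ge\Bigl(1-\frac1m\Bigr)\Bigl(1+\frac m{2N}\Bigr).
\]
\item[2)] {\bf Optimal number of edges:} For all $m\ge2$ and $0\le\eps\le1/2$,
\[
\frac{\binom m2}{1+16m\eps}\le N_\eps(m)\le\min\Bigl\{\binom m2,\frac{Cm}\eps\Bigr\}.
\]
\item[3)] {\bf Interior nodes:} Let $m$ be sufficiently large and $m^{-0.9}\le\eps\le1/2$. There is a loop-less network on $m$ nodes with the following property. Every loop-less network that contains these nodes, has any number of further nodes, and reproduces their effective resistances within $1\pm\eps$ has at least $m/(2\cdot10^5\eps)$ edges.
\end{enumerate}
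\end{theorem}

Statement 1) is an equality for the uniform complete graph. In statement 2) we read $Cm/0$ as infinity. The two bounds there coincide at $\eps=0$ and differ by at most a constant factor throughout. For $\eps>1/m$ the lower bound is the one conjectured in \cite{KK}. Statement 3) shows that retaining interior nodes, as in \cite{RS}, saves at most a constant factor in the worst case. Its proof is a counting argument of the type used for cut sketches in \cite{CKST}.

{\em Proof of Theorem \ref{thm:lower}}.
Put $\Pi=I-\one\one^T/m$. For statement 1), scale the weights so that the effective resistances lie in $[2/\sqrt\rho,\,2\sqrt\rho]$. Foster's identity reads $\sum_fc_fR_f=\tr(LL^\dagger)=m-1$. Moreover, $\tr L=2\sum_fc_f$ and $m\tr L^\dagger=\sum_{i<j}R_{ij}$. Hence both $\tr L$ and $\tr L^\dagger$ are at most $(m-1)\sqrt\rho$. For $M=L-\Pi$ we obtain
\begin{equation}\label{eq:upper}
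\tr(ML^\dagger M)=\tr L+\tr L^\dagger-2(m-1)\le2(m-1)(\sqrt\rho-1)\le m(\rho-1).
\end{equation}

Let $d_j=L_{jj}$ and $D=\operatorname{diag}(d_j)$. Since $L\preceq2D$, every $z\perp\one$ satisfies
\[
z^TL^\dagger z=\max_y\,(2z^Ty-y^TLy)\ge\tfrac12z^TD^{-1}z.
\]
Apply this to the columns of the symmetric matrix $M$. This gives
\[
\tr(ML^\dagger M)\ge\sum_j\frac{\|Me_j\|^2}{2d_j}.
\]
If node $j$ has $k_j$ neighbors, then the Cauchy--Schwarz inequality and the inequality of arithmetic and geometric means give
\begin{align*}
\|Me_j\|^2&=d_j^2+\sum_{f\ni j}c_f^2-2d_j+1-\frac1m\\
&\ge d_j^2\Bigl(1+\frac1{k_j}\Bigr)+1-\frac1m-2d_j
\ \ge\ 2d_j\Bigl(\sqrt{(1+1/k_j)(1-1/m)}-1\Bigr).
\end{align*}
The function $k\mapsto\sqrt{1+1/k}$ is convex, and the average of the $k_j$ is $2N/m$. Therefore
\[
\tr(ML^\dagger M)\ge m\Bigl(\sqrt{(1+m/(2N))(1-1/m)}-1\Bigr).
\]
Comparison with \eqref{eq:upper} proves statement 1).

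The upper bound in statement 2) follows from Lemma \ref{lem:exact} and Theorem \ref{thm:main}. For the lower bound, take a unit star whose $m$ leaves are the boundary nodes. All boundary resistances equal $2$. So any $\eps$-reduction has $\rho\le(1+\eps)/(1-\eps)$, and hence $\rho^2-1\le16\eps$. Statement 1) rearranges to $N\ge\binom m2/(1+m(\rho^2-1))$, which proves the claim.

In statement 3) we may assume $\eps\le1/100$, since otherwise connectivity gives the bound. Put
\[
k=\lfloor1/(100\eps)\rfloor,\qquad q=\lfloor m/(2k)\rfloor .
\]
Then $k\ge1/(200\eps)$, $qk\ge m/4$, and $q\ge m^{0.1}$. Fix $k$ left groups and $k$ right groups of $q$ nodes each, all disjoint. Join each left group to each right group by a perfect matching. This can be done in $(q!)^{k^2}$ ways. For each resulting unweighted graph $H$, consider the network on $m$ nodes with Laplacian $\Pi+L_H/(3k)$. All its effective resistances are at most $2$.

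On the matched nodes, $H$ is $k$-regular. Let $W$ be its adjacency matrix there. For distinct matched nodes $i,j$,
\[
R_{ij}=\frac34\,b_{ij}^T\Bigl(I-\frac W{4k}\Bigr)^{-1}b_{ij}=\frac34\Bigl(2-\frac{W_{ij}}{2k}+\xi_{ij}\Bigr),\qquad|\xi_{ij}|\le\frac1{6k}.
\]
The bound on $\xi_{ij}$ follows from the Neumann series, because the entries of $W^t$ lie in $[0,k^{t-1}]$ for $t\ge1$. Consequently, any two networks of the family differ in some effective resistance by at least $1/(8k)>12\eps$.

Suppose that each network of the family is approximated within $1\pm\eps$ by a network with at most $N$ edges. We may assume $N\le m^2$. Put $\eta=\eps/(9m^2)$, and round each approximating network in two steps.

First add $\eta$ to the conductance of every edge. An optimal unit potential takes values in $[0,1]$, so by the Dirichlet principle each effective conductance grows by at most $m^2\eta$. The boundary resistances are at most $3$, so they fall by at most $9m^2\eta=\eps$.

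Then round every edge resistance up to a multiple of $\eta$. A unit current carries at most $1$ through each edge, so by the Thomson principle the effective resistances grow by at most $m^2\eta\le\eps$.

The boundary resistances of the rounded network are within $3\eps$ of those it approximates. Hence different members of the family have different rounded networks. A rounded network has at most $m^2+1$ nodes, and each edge has one of at most $\lceil\eta^{-2}\rceil\le82m^6$ resistances. For large $m$ there are thus at most $m^{12N}$ rounded networks. Using $q!\ge q^{q/2}$, we obtain
\[
12N\log m\ge k^2\log q!\ge\frac{qk^2}2\log q\ge\frac{m\log m}{16000\,\eps}.
\]
This proves statement 3).
\qquad\endproof

\subsection{Reduction within the Original Topology}

The network of Theorem \ref{thm:main} is a subgraph of $G_\red$, which may be complete even when the original graph $G$ is planar. To preserve the topology we keep some interior nodes. A {\em reweighted minor} of a loop-less network is a connected network obtained by deleting edges, contracting edges, and changing weights, without merging two boundary nodes. Parallel edges are combined, and an edge whose ends have been merged is dropped. We write $L_\red(H)$ for the Kron reduction of $H$ onto $\alpha$.

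\begin{theorem}[\bf Reduction to a Minor]\label{thm:minor}
Let $G$ be a loop-less network with $m$ boundary nodes, and let $\eps\in(0,1)$. There is a reweighted minor $H$ of $G$ for which the following statements hold:
\begin{enumerate}
\item[1)] {\bf Size:} $H$ has at most $10^6m/\eps^2$ edges.
\item[2)] {\bf Boundary behavior:} $(1-\eps)L_\red(G)\preceq L_\red(H)\preceq(1+\eps)L_\red(G)$.
\end{enumerate}
\end{theorem}

In particular, $H$ inherits every minor-closed property of $G$, such as planarity or a bound on the treewidth. A strictly loopy network can be treated by making the ground an additional boundary node \cite[Lemma 3.1]{DB}. The order $m/\eps^2$ cannot be improved in general: for $m=n$ the minors are subgraphs, and the lower bound for the complete graph in \cite[Section 4]{BSS} applies.

The proof uses the elementary moves of \cite{LS}. They are chosen there at random, and here by means of the barrier \eqref{eq:Phi}.

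{\em Proof of Theorem \ref{thm:minor}}.
We first show how to halve the number of edges. Let $H_0$ be a network with $N\ge40000\,m$ edges. Use $\Phi$ with this $N$ and with $p=m-1$, so that $3\theta\le1/2$. Choose $Y\in\R^{m\times p}$ whose columns span $\one^\perp$ and which satisfies $Y^TL_\red(H_0)^\dagger Y=I$.

For a reweighted minor $H$ of $H_0$, let $N(H)$ be its number of edges, and let $Y_H$ be $Y$ padded with zero rows at the interior nodes. By Lemma \ref{lem:exact},
\[
F(H):=Y_H^TL_H^\dagger Y_H=Y^TL_\red(H)^\dagger Y.
\]
For an edge $f$ of $H$ put
\[
v_f=\sqrt{c_f}\,Y_H^TL_H^\dagger b_f,\qquad\kappa_f=c_fb_f^TL_H^\dagger b_f\in(0,1].
\]
Then $\sum_fv_fv_f^T=F(H)$.

By the Sherman--Morrison formula, multiplying $c_f$ by $1+\sigma$ changes $F(H)$ by
\[
-\frac{\sigma}{1+\sigma\kappa_f}\,v_fv_f^T .
\]
The limit $\sigma\to\infty$ is contraction of $f$. The value $\sigma=-1$ is deletion, which preserves connectivity if $\kappa_f<1$. Hence the change $t\,v_fv_f^T$ can be realized for every real $t$ with $-1/\kappa_f\le t\le1/(1-\kappa_f)$, and the finite endpoints of this interval remove an edge. Put $t_f=1/\max\{\kappa_f,1-\kappa_f\}\le2$. Both changes $\pm t_fv_fv_f^T$ can be realized, neither adds an edge, and at least one removes an edge.

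Define
\[
K(H)=N(H)+\Phi(F(H)-I),
\]
so that $K(H_0)=N$. Suppose that $K(H)\le N$ and $N(H)>N/2$. By Lemma \ref{lem:barrier}, $F(H)\preceq2I$. With $B$ taken at $F(H)-I$, it follows that $\sum_fv_f^TBv_f\le4p/\theta$. So some edge has $v_f^TBv_f\le8p/(\theta N)$, and for this edge
\[
h(t_fv_fv_f^T)\le\frac{256\,p^2}{\theta^2N^2}=\frac p{4N}\le\frac14 .
\]
Average over the two changes $\pm t_fv_fv_f^T$. The linear terms in \eqref{eq:second} cancel, so $\Phi$ grows by at most $1/4$ on average. The number of edges falls by at least $1/2$ on average. Thus one of the two moves lowers $K$ by at least $1/4$. After that move $\|F-I\|<1/2$, by Lemma \ref{lem:barrier}. Merging two boundary nodes would make $F$ singular, so the result is again a reweighted minor.

Since $K\ge0$, after at most $4N$ moves we reach a minor $H_1$ with $N(H_1)\le N/2$ and $\|F(H_1)-I\|\le\delta:=96\sqrt{m/N}$. In other words,
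\[
(1+\delta)^{-1}L_\red(H_0)\preceq L_\red(H_1)\preceq(1-\delta)^{-1}L_\red(H_0).
\]

Repeat this halving, starting from $G$, as long as there are more than $10^6m/\eps^2$ edges. The errors satisfy
\[
\sum_t\delta_t\le\frac{96\,\eps/1000}{1-1/\sqrt2}\le\frac\eps3 .
\]
The accumulated factors therefore lie between $1-\eps/3$ and $(1-\eps/3)^{-1}\le1+\eps$.
\qquad\endproof

\section{Conclusions}\label{sec:conc}

We determined, up to a constant factor, the number of edges that a reduced network needs in order to reproduce the boundary resistances within a relative error $\eps$. The answer is $m^2/(1+m\eps)$, and exact Kron reduction is its endpoint $\eps=0$. The same number of edges suffices to retain the degrees and loads exactly and to approximate the transfer resistances and the spectrum. For reductions that are minors of the original graph, we obtained the optimal order $m/\eps^2$ for spectral approximation.

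Three questions remain. The first is whether a minor with $O(m/\eps)$ edges can preserve the boundary resistances. Our bounds leave a gap between $m/\eps$ and $m/\eps^2$ for this problem. The second is whether interior nodes can save more than a constant factor when $\eps$ is close to $1/m$, a range that statement 3) of Theorem \ref{thm:lower} does not cover. The third is practical. Our constants are large and the construction does not run in nearly linear time, and both would have to improve before it could be used in circuit simulation.

\end{document}
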